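# Control of the continuum by a uniform electric field: possible on the line, impossible in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the global approximate controllability of a quantum particle in a decaying potential $V$ driven by a spatially uniform electric field. On the line, for every nonzero $V\in L^2$ and for a class of long-range potentials, the propagators are strongly dense in the unitary group. No bound state, non-resonance or genericity assumption is needed. In every dimension $d\ge2$, controllability fails for $C^1$ short-range potentials. It also fails for the hydrogen atom. The positive result uses Mirrahimi's combination of Lyapunov feedback and dispersion to recover the part of the wave that has already dispersed.

## 1. The problem and the results

A particle in a laser field obeys, in the dipole approximation,

$$
i\partial_t\psi=\big(H-E(t)\cdot x\big)\psi,\qquad H=-\tfrac12\Delta+V(x),\qquad x\in\mathbb R^d. \tag{1}
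$$

Here $V$ is real, and the control $E(t)\in\mathbb R^d$ is piecewise constant. For all potentials below, $H-E\cdot x$ is essentially self-adjoint on $C_c^\infty$ by the Faris–Lavine theorem [17, Theorem X.38 and its corollary]. A *propagator* is a finite product of operators $e^{-it(H-E\cdot x)}$ with $t\ge0$. The system is *approximately controllable* if propagators can take any unit vector of $L^2$ arbitrarily close to any other.

If $V$ decays, $H$ has continuous spectrum and the particle can escape. We ask whether (1) is approximately controllable in this case. Continuous spectrum is a long-standing obstacle in quantum control; see the surveys [5] and [12, §2.2.4].

### Previous results

- **Point spectrum.** Global approximate controllability holds under non-resonance and coupling conditions. This is due to Chambrion, Mason, Sigalotti and Boscain [7], Nersesyan [15], and Boscain, Caponigro, Chambrion and Sigalotti [4]. Here recurrence allows one to reverse the drift (see Keyl [11]). This mechanism is absent for absolutely continuous spectrum.
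- **Mixed spectrum.** Mirrahimi [13] and Chambrion [6] steer between *bound* states, under non-degeneracy conditions, with a decaying or truncated control potential.
- **Arbitrary spectrum, other controls.** Beauchard and Pozzoli prove global approximate controllability, even in small time, with controls $u_1|x|^2+u_2W(x)$ for generic $W$ [2], and after adding to (1) a further control $u(t)e^{-|x|^2/2}$ [3]. Pozzoli [16] extends this to magnetic drifts. These proofs need a non-affine control potential of arbitrarily large amplitude, which (1) does not have.
- **Obstructions for (1).** The harmonic oscillator is not controllable (Mirrahimi and Rouchon [14]). For smooth subquadratic $V$, controllability fails in *small* time (Beauchard, Coron and Teismann [1]).

To my knowledge, the large-time question had not been decided for any nonzero decaying potential, in any dimension.

### New results

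We write $\|\cdot\|$ for the $L^2$ norm and $\hat f$ for the unitary Fourier transform.

**Theorem 1.** *Let $d=1$ and $V=V_1+V_2\ne0$, where $V_1\in L^2(\mathbb R)$, $V_2'\in L^2(\mathbb R)$, and $V_2\to0$ at infinity. Then the propagators of (1) are strongly dense in the unitary group of $L^2(\mathbb R)$.*

Thus one scalar control approximately steers any finite orthonormal family to any other of the same size. The theorem covers finite wells, the soft Coulomb atom, and $\pm(1+x^2)^{-\alpha}$ for all $\alpha>0$. It also covers barriers with purely absolutely continuous spectrum. The condition $V\neq0$ is necessary, since for $V=0$ the field only translates $|\hat\psi|$.

**Theorem 2.** *Assume one of the following.*

*(a) $d=2$, $V\in L^p$ for some $1\le p<2$, and $\nabla V\in L^2\cap L^\infty$.*

*(b) $d\ge3$ and $V=Z/|x|+V_s$, where $Z\in\mathbb R$ and $V_s\in L^p$ for some $p\geq 2$ with $d/2<p<d$.*

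*Let $g\in C_c^\infty$ with $\|g\|=1$. For $T\ge1$, let $\psi_T$ solve (1) with initial value $T^{-d/2}e^{i|x|^2/2T}g(x/T)$. There are $C,\kappa>0$ such that, for all $T$, all controls and all $t\ge0$,*

$$
\Big\|\,\big|\hat\psi_T\big(t,\cdot+\textstyle\int_0^tE\big)\big|-|g|\,\Big\|\le CT^{-\kappa}. \tag{2}
$$

*Moreover, for every $\varphi\in L^2$,*

$$
\lim_{T\to\infty}\ \sup_{E,\,t}\ \Big(|\langle\varphi,\psi_T(t)\rangle|+\|\mathbf 1_{(-\infty,0]}(H)\psi_T(t)\|\Big)=0. \tag{3}
$$

*In particular, (1) is not approximately controllable.*

Case (b) includes hydrogen and every one-electron molecule with fixed nuclei. For these systems, no field of any strength or duration recaptures an appreciable part of a sufficiently dispersed electron.

**Corollary.** *Let $0\ne V\in C^1(\mathbb R^d)$ satisfy $|V|+|\nabla V|\le C(1+|x|)^{-1-\alpha}$ for some $\alpha>0$. Then (1) is approximately controllable if and only if $d=1$.*

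Theorem 1 uses long times and large fields. We make no claim under an a priori bound on $|E|$.

### The idea

Mirrahimi [13] builds a Lyapunov function from the populations of bound states. His feedback multiplies transition amplitudes by the amplitudes already present in those states, and it serves to compute an open-loop control. Dispersive estimates make the closed loop tractable. The mass that disperses is given up.

We apply this type of feedback after the whole wave has dispersed. The target is a faint moving wave packet, the *seed*, which crosses the dispersed wave. At large scales the closed loop reduces to two transport equations. The seed absorbs almost all the mass, and its final shape does not depend on the initial state. Two different states can therefore be sent to the same seed, and time-reversal symmetry connects them.

The field can produce the required coupling only through averages of translates of $V$. This imposes a fixed $L^1$ budget. On the line, a seed of relative width $\delta$ costs only $O(\sqrt\delta)$, so any nonzero $V$ suffices.

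## 2. What the field can simulate

In Sections 2–5, $V$ is as in Theorem 1 and $D=-i\partial_x$. Let $\mathcal S$ be the strong closure of the set of propagators within the unitary group. It is a semigroup.

Call a self-adjoint operator $A$ *available* if $e^{-itA}\in\mathcal S$ for all $t\ge0$. For operators having $C_c^\infty$ as a core, availability is preserved by:

- positive multiples, and sums that are essentially self-adjoint on $C_c^\infty$ (Trotter's formula [17, VIII.31]);
- limits, in the sense that $A_n\varphi\to A\varphi$ for all $\varphi\in C_c^\infty$ [17, VIII.21, VIII.25];
- conjugation by $U$, if $U,U^*\in\mathcal S$.

Let $K$ denote complex conjugation. Part (i) of the next lemma is standard; compare [3].

**Lemma 3.**

*(i) $\mathcal S$ contains $e^{iax}$, $e^{iaD}$ and $e^{ia}$ for all real $a$.*

*(ii) If $U\in\mathcal S$, then $KU^*K\in\mathcal S$.*

*(iii) $\frac12D^2+V*\nu$ is available for every compactly supported measure $\nu\ge0$ of mass at most $1$.*

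*Proof.* (i) As $\varepsilon\downarrow0$ we have $\varepsilon(H\pm x/\varepsilon)\to\pm x$, so $\pm x$ are available. Hence so are

$$
\varepsilon e^{\mp ix/\varepsilon}He^{\pm ix/\varepsilon}=\varepsilon H\pm D+\tfrac1{2\varepsilon}.
$$

Fix $t>0$ and let $\varepsilon\to0$ along a sequence with $e^{-it/2\varepsilon}=e^{ia}$. This gives $e^{ia}e^{\mp itD}\in\mathcal S$, and (i) follows.

(ii) The map $U\mapsto KU^*K$ is strongly continuous on the unitary group. It reverses products and fixes each $e^{-it(H-Ex)}$.

(iii) By (i), $\frac12D^2+V(\cdot-a)$ is available. Letting $a\to\infty$ shows that $\frac12D^2$ is available. Now take convex combinations, and then limits of the potentials in $L^2_{\rm loc}$. ∎

Fix a smooth compactly supported probability density $\eta$ such that $W=V*\eta\ne0$. Then $W$ is smooth, $W\to0$ at infinity, and $0\ne W'\in L^2$. Put

$$
m=\sqrt{2\pi}\,\widehat{W'},\qquad \Omega=\{k:m(k)\ne0\},
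$$

choosing the representative so that $m(-k)=\overline{m(k)}$. The set $\Omega$ is symmetric and has positive measure.

For small $h>0$ we use the variables $\tau=ht$ and $X=hx$, and we set $\Psi(\tau,X)=h^{-1/2}\psi(t,x)$. Call $\rho\in C_c^\infty([1,\tau_*]\times\mathbb R)$ *admissible* if $\rho\ge0$ and $\int\rho(\tau,X)\,dX\le1$ for every $\tau$. For any real $\rho\in C_c^\infty([1,\tau_*]\times\mathbb R)$, put

$$
P[\rho](\tau,X)=\int W\Big(\frac{X-Y}h\Big)\rho(\tau,Y)\,dY .
$$

For admissible $\rho$, the evolution from $\tau=1$ to $\tau=\tau_*$ under

$$
ih\partial_\tau\Psi=-\tfrac{h^2}2\partial_X^2\Psi+P[\rho]\Psi \tag{4}
$$

is an element of $\mathcal S$, written in the new variables. Indeed, at each time the potential has the form $V*\nu$ of Lemma 3(iii). It is also continuous in time with values in $L^\infty$, so piecewise constant approximations converge.

The next lemma computes the effect of an oscillating density.

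**Lemma 4.** *Let $\beta\in C_c^\infty([1,\tau_*]\times\mathbb R)$. Let real functions $\Phi^h$ converge in $C^\infty_{\rm loc}$ to $\Phi$, where $\partial_X\Phi=v-X/\tau$. Put $F=\beta e^{i\Phi^h/h}$. Then, as $h\to0$,*

$$
\int W'(x)F(\tau,X-hx)\,dx=m(v-X/\tau)F(\tau,X)+o(1)
$$

*in $L^2(dX)$, uniformly in $\tau$.*

*Proof.* Replace $W'$ by an arbitrary $w\in L^2$, and $m$ by $\sqrt{2\pi}\,\hat w$. For $w\in C_c^\infty$, the claim follows from Taylor's formula. By density, it suffices to bound both the integral and $m(v-X/\tau)F$ by $C\|w\|$ in $L^2$.

For $m(v-X/\tau)F$ this is a change of variable. The integral equals $m(hD)F$. For small $h$ we have $|\partial_X^2\Phi^h|\ge1/(2\tau_*)$ on a rectangle containing $\operatorname{supp}\beta$. Van der Corput's lemma gives $\|\hat F\|_\infty\le Ch^{1/2}$. Hence

$$
\|m(hD)F\|^2\le Ch\int|m(hk)|^2dk=C\|m\|^2.\qquad∎
$$

## 3. The Lyapunov feedback

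Fix a velocity $v$, and write $y=X/\tau$ and $z=X-v\tau$. We shall couple a dispersed wave of amplitude $a$ to a seed of amplitude $b$ through

$$
\Big(\partial_\tau+y\partial_X+\frac1{2\tau}\Big)a=-\bar q\,b,\qquad(\partial_\tau+v\partial_X)b=q\,a, \tag{5}
$$

where $q(\tau,X)$ is a complex control. The sum $\|a\|^2+\|b\|^2$ is conserved.

As in [13], we take one minus the target population, $\mathcal V=1-\|b\|^2$, as Lyapunov function. Its derivative is $-2\operatorname{Re}\int qa\bar b\,dX$. For a gain $c>0$, the feedback

$$
q=\tfrac c2\,|v-y|\;b\,\bar a \tag{6}
$$

therefore gives $\dot{\mathcal V}=-c\int|v-y||a|^2|b|^2dX\le0$.

The weight $|v-y|$ makes the closed loop explicitly solvable. Its intensities satisfy the laser amplifier equations of Frantz and Nodvik [9].

Let $I$ be a compact interval with $v\notin I$. Let $g,s\in C_c^\infty$ have norm $1$, with $\operatorname{supp}g\subset I$ and $s$ real. If $v>\max I$, put

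$$
M(y)=\int_{-\infty}^y|g|^2,\qquad N(z)=\int_z^\infty s^2 .
$$

We say that $\tau$ is *before the crossing* if $v\tau+\operatorname{supp}s$ lies to the left of $\tau I$, and *after the crossing* if it lies to the right. If $v<\min I$, replace $M,N$ by $1-M,1-N$, and exchange left and right.

**Lemma 5.** *Put $\Gamma=e^{-cM(y)}+N(z)$. The smooth functions*

$$
a=\tau^{-1/2}g(y)\,e^{-cM(y)/2}\,\Gamma^{-1/2},\qquad b=s(z)\,(c\Gamma)^{-1/2}
$$

*solve (5)–(6) for $\tau\ge1$, and satisfy*

$$
|a|\le|g(y)|,\qquad |b|\le c^{-1/2}e^{c/2}|s(z)|. \tag{7}
$$

*Before the crossing, $a=\tau^{-1/2}g(y)$ and $\|b\|^2=(\log2)/c$. After the crossing, $\|a\|^2\le(\log 2)/c$ and*

$$
b=s(z)\big[c\,(e^{-c}+N(z))\big]^{-1/2}. \tag{8}
$$

*This last function is real and independent of $g$.*

*Proof.* The field $\partial_\tau+v\partial_X$ annihilates $z$ and maps $y$ to $(v-y)/\tau$. The field $\partial_\tau+y\partial_X$ annihilates $y$ and maps $z$ to $y-v$. Hence

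$$
(\partial_\tau+v\partial_X)\Gamma=-c|v-y||a|^2\Gamma,
$$

and, for $y\in I$,

$$
(\partial_\tau+y\partial_X)\Gamma=c|v-y|b^2\Gamma .
$$

These identities give (5)–(6). The bounds (7) follow from $\Gamma\ge e^{-cM}\ge e^{-c}$.

Before the crossing, $N=0$ on $\operatorname{supp}a$ and $M=0$ on $\operatorname{supp}b$. Thus $a=\tau^{-1/2}g(y)$ and $\|b\|^2=c^{-1}\int_0^1(1+N)^{-1}dN$.

After the crossing, $N=1$ on $\operatorname{supp}a$ and $M=1$ on $\operatorname{supp}b$. This gives (8) and

$$
\|a\|^2=\int_0^1\frac{e^{-cM}}{1+e^{-cM}}\,dM\le\frac{\log2}c .\qquad∎
$$

## 4. Realizing the feedback

A *configuration* is a list $(I_j,v_j)_{j=1}^n$ of pairwise disjoint compact intervals $I_j$ and velocities $v_j\notin\bigcup_lI_l$. The $v_j$ need not be distinct. A family of unit vectors $(f_j)$ is *adapted* to the configuration if each $\hat f_j$ vanishes almost everywhere outside $I_j\cap(v_j-\Omega)$.

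**Proposition 6.** *Let $(f_j)$ and $(\tilde f_j)$ be adapted to the same configuration, and let $\varepsilon>0$. There are real $B_j\in C_c^\infty$ with the following property. For every sufficiently small $h$, there are $U,\tilde U\in\mathcal S$ such that, for all $j$, both $Uf_j$ and $\tilde U\tilde f_j$ lie within $\varepsilon$ of*

$$
e^{iv_jx}h^{1/2}B_j(hx).
$$

*Proof.* We prove this with $7\varepsilon$ in place of $\varepsilon$. The choices in Steps 1 and 2 are common to both families, and they determine the $B_j$. The parameter $h$ is chosen last.

**Step 1: geometry.** Truncate and renormalize the vectors, at a cost of $\varepsilon$. We may then assume that for some $\Lambda$,

$$
|\hat f_j|\le\Lambda,\qquad \hat f_j(y)=0\ \text{ whenever }\ |m(v_j-y)|<1/\Lambda,
$$

and likewise for $\tilde f_j$. Fix $c$ with $(\log2)/c<\varepsilon^2$.

Choose $r_\pm>0$ such that $r_-\le|y-v_j|\le r_+$ for all $j$ and all $y\in\bigcup_lI_l$. Choose numbers $z_j$, each with the sign of $y-v_j$ on $I_j$, and a time $\tau_*$, so that the intervals

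$$
J_j=\Big[\frac{|z_j|-1}{r_+},\ \frac{|z_j|+1}{r_-}\Big]
$$

are pairwise disjoint subsets of $(1,\tau_*)$. It suffices to let $|z_j|$ be large and grow rapidly with $j$.

Fix a real unit vector $s_*\in C_c^\infty(-1,1)$. For $0<\delta\le1$ put

$$
s_j(z)=\delta^{-1/2}s_*\big((z-z_j)/\delta\big).
$$

Given smooth unit vectors $g_j$ supported in $I_j$, with $|g_j|\le2\Lambda$, let $a_j,b_j,q_j$ be the solution of Lemma 5 with data $I_j,v_j,g_j,s_j$. By construction, $\tau=1$ is before each crossing and $\tau=\tau_*$ is after each crossing.

If $b_j(\tau,X)\ne0$ and $X/\tau\in\bigcup_lI_l$, then $\tau\in J_j$. In particular, $q_l$ is supported where $\tau\in J_l$ and $y\in I_l$. Therefore

$$
q_l\,a_j=q_l\,b_j=0\qquad(l\ne j). \tag{9}
$$

**Step 2: the budget.** Given smooth functions $\mu_j$ with $|\mu_j|\le\Lambda$, put $\beta_j=iq_j\mu_j(y)$. By (6) and (7),

$$
|v_j-y|\,|\beta_j|\le C_0\delta^{-1/2},
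$$

where $C_0$ does not depend on $\delta$, $g_j$ or $\mu_j$. Take $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Set

$$
\rho_0=3C_0\delta^{-1/2}\sum_j\chi\Big(\frac{X-v_j\tau-z_j}\delta\Big).
$$

Then $\int\rho_0\,dX\le12nC_0\sqrt\delta$. Fix $\delta$ so that this is at most $1$.

Define $B_j=b_j(\tau_*,\cdot)$. By (8), it is real and independent of $g_j$. From now on we treat the family $(f_j)$; the other is treated in the same way.

**Step 3: smoothing.** By mollification, choose sequences of functions $g_j,\mu_j$ as above such that

- $g_j\to e^{-i\pi/4}\hat f_j$ almost everywhere;
- $\mu_j\to1/m(v_j-\cdot)$ almost everywhere on $\{\hat f_j\ne0\}$.

By dominated convergence, $g_j\,(\mu_j\,m(v_j-\cdot)-1)\to0$ in $L^2$. Put

$$
e_j=q_j\,\big(\mu_j(y)m(v_j-y)-1\big).
$$

The bounds (7) are uniform along these sequences, and $|q_j|\le C|g_j(y)|$. We can therefore fix $g_j,\mu_j$ so that, for all $j$ and $l$,

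$$
\|g_j-e^{-i\pi/4}\hat f_j\|<\varepsilon,\qquad \sup_\tau\big\|e_l\,(|a_j|+|b_j|)\big\|<\frac\varepsilon{n\tau_*}. \tag{10}
$$

**Step 4: phases.** Let $P^h=P[\rho_0]$. Derivatives of $P^h$ can be moved onto $\rho_0$, and $W$ is bounded and tends to zero at infinity. Hence $P^h$ and all its derivatives tend to zero uniformly as $h\to0$. We need not have $P^h=o(h)$, so we include this potential in the phases.

Let $S$ and $S_j$, which depend on $h$, solve

$$
\partial_\tau\Theta+\tfrac12(\partial_X\Theta)^2+P^h=0 \tag{11}
$$

on $[1,\tau_*]\times\mathbb R$, with $S(1,X)=X^2/2$ and $S_j(\tau_*,X)=v_jX$.

When $P^h=0$, the characteristic maps are $X_0\mapsto\tau X_0$ and $X_0\mapsto X_0+v_j(\tau-\tau_*)$. The true characteristic maps differ from these by $o(1)$ in every $C^k$ norm, so they are diffeomorphisms for small $h$. Thus the solutions exist, and in $C^\infty_{\rm loc}$,

$$
S\to X^2/2\tau,\qquad S_j\to v_jX-\tfrac12v_j^2(\tau-\tau_*).
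$$

Put $\Phi_j=S_j-S$. Then $\partial_X\Phi_j\to v_j-y$.

**Step 5: the control.** Define

$$
\rho=\rho_0+\sum_j2\operatorname{Re}\,h\partial_X\big(\beta_je^{i\Phi_j/h}\big).
$$

The $j$th summand has integral zero and is bounded by $2C_0\delta^{-1/2}+o(1)$. It is supported where the $j$th cutoff in $\rho_0$ equals $1$. So $\rho$ is admissible for small $h$.

Integration by parts and Lemma 4 give $P[\rho]=P^h+G$, where

$$
G=G_0+2h\operatorname{Re}\sum_lie_le^{i\Phi_l/h}+o(h),\qquad G_0=ih\sum_l\big(q_le^{i\Phi_l/h}-\bar q_le^{-i\Phi_l/h}\big). \tag{12}
$$

Here and below, remainders are measured in $L^2(dX)$, uniformly in $\tau$.

**Step 6: an approximate solution.** Let $\mathcal L=ih\partial_\tau+\frac{h^2}2\partial_X^2-P^h$. For any amplitude $w$ and phase $\Theta$,

$$
e^{-i\Theta/h}\mathcal L(we^{i\Theta/h})=-\big(\Theta_\tau+\tfrac12\Theta_X^2+P^h\big)w+ih\big(w_\tau+\Theta_Xw_X+\tfrac12\Theta_{XX}w\big)+\tfrac{h^2}2w_{XX}. \tag{13}
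$$

Put $\Psi_j=a_je^{iS/h}+b_je^{iS_j/h}$. By (5), (11) and (13),

$$
\mathcal L\Psi_j=ih\big(q_ja_je^{iS_j/h}-\bar q_jb_je^{iS/h}\big)+o(h).
$$

Using (9), we obtain $(\mathcal L-G_0)\Psi_j=-ihR_j+o(h)$, where

$$
R_j=q_jb_je^{i(2S_j-S)/h}-\bar q_ja_je^{i(2S-S_j)/h}.
$$

Both terms of $R_j$ are non-resonant. Indeed, for $\Theta=2S_j-S$ and for $\Theta=2S-S_j$, equation (11) gives

$$
\Theta_\tau+\tfrac12\Theta_X^2+P^h=(\partial_X\Phi_j)^2\to(v_j-y)^2,
$$

and $|v_j-y|\ge r_-$ on $\operatorname{supp}q_j$. By (13), the corrector $\Xi_j=-ih(v_j-y)^{-2}R_j$ satisfies $\mathcal L\Xi_j=ihR_j+o(h)$. Also $\|G\Xi_j\|\le\|G\|\,\|\Xi_j\|_\infty=O(h^2)$.

Since $\Psi_j$ is uniformly bounded, (10) and (12) yield

$$
\|(\mathcal L-G)(\Psi_j+\Xi_j)\|\le2h\varepsilon/\tau_*+o(h).
$$

The corrector vanishes at $\tau=1$ and $\tau=\tau_*$. By Duhamel's formula, the evolution (4) maps $\Psi_j(1)$ to within $2\varepsilon+o(1)$ of $\Psi_j(\tau_*)$.

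**Step 7: conclusion.** Let $U\in\mathcal S$ be the free evolution $e^{-iD^2/2h}$ followed by the evolution (4). Recall the dispersive asymptotics [17, IX.31]:

$$
e^{-itD^2/2}f=(it)^{-1/2}e^{ix^2/2t}\hat f(x/t)+o(1)\quad\text{in }L^2,\qquad t\to\infty.
$$

In the new variables, the state at $\tau=1$ is therefore $e^{-i\pi/4}\hat f_j(X)e^{iX^2/2h}+o(1)$. By (10) and Lemma 5, this is within $2\varepsilon+o(1)$ of $\Psi_j(1)$. Thus the initial seed is simply counted as part of the error.

By Lemma 5 again, $\Psi_j(\tau_*)$ is within $\varepsilon$ of $B_j(X)e^{iv_jX/h}$. Including the truncation in Step 1, the total error is at most $6\varepsilon+o(1)$. ∎

## 5. Proof of Theorem 1

### 5.1 Moving momenta

Proposition 6 changes momenta only by elements of $\Omega$, so we iterate it. Let $\Omega^*$ be the set of nonzero Lebesgue density points of $\Omega$. It is symmetric and has positive measure.

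Say that a family of unit vectors $(f_j)_{j=1}^n$ *concentrates at* $\mathbf y\in\mathbb R^n$ if, for all $r,\varepsilon>0$, some $U\in\mathcal S$ satisfies

$$
\|\widehat{Uf_j}\|_{L^2(|k-y_j|>r)}<\varepsilon\qquad\text{for all }j.
$$

By Proposition 6, a family adapted to $(I_j,v_j)$ concentrates at $\mathbf v$.

Call $\mathbf y\to\mathbf v$ a *move* if the $y_j$ are distinct, $v_j-y_j\in\Omega^*$ for all $j$, and $v_j\ne y_l$ for all $j,l$.

**Lemma 7.** *Suppose two families concentrate at $\mathbf y$, and $\mathbf y\to\mathbf v$ is a move. For every $\varepsilon>0$ there are $\sigma\in(-\varepsilon,\varepsilon)$ and real $B_j\in C_c^\infty$ such that, for all small $h$, each family is mapped by an element of $\mathcal S$ to within $\varepsilon$ of*

$$
\big(e^{i(v_j+\sigma)x}h^{1/2}B_j(hx)\big)_j .
$$

*In particular, any family that concentrates at $\mathbf y$ also concentrates at $\mathbf v$.*

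*Proof.* Let $I_j=[y_j-r,y_j+r]$. For small $r$, the list $(I_j,v_j+\sigma)$ is a configuration for every $|\sigma|\le r$. Using elements of $\mathcal S$, map the two families to within $r$ of unit vectors $\varphi_j,\tilde\varphi_j$ with Fourier support in $I_j$.

Write $k_j=v_j-y_j$. By Fubini's theorem,

$$
\frac1{2r}\int_{-r}^r\int|\hat\varphi_j(k)|^2\,\mathbf 1_{\{v_j+\sigma-k\notin\Omega\}}\,dk\,d\sigma\le\frac{|[k_j-2r,k_j+2r]\setminus\Omega|}{2r}.
$$

The right side tends to zero with $r$, because $k_j\in\Omega^*$. Sum this inequality over all $2n$ vectors. We find one $\sigma\in[-r,r]$ for which both families are within $o(1)$ of families adapted to $(I_j,v_j+\sigma)$. Fix a small $r$ and apply Proposition 6. ∎

**Lemma 8.** *Any two points $\mathbf y,\tilde{\mathbf y}\in\mathbb R^n$, each with distinct entries, are joined by a finite chain of moves.*

*Proof.* Take a symmetric set $\Omega_0\subset\Omega^*$ of finite positive measure. The function $\mathbf 1_{\Omega_0}*\mathbf 1_{\Omega_0}$ is continuous and positive at $0$, hence positive on some interval $(-r_0,r_0)$.

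Points with distinct entries are dense in $\mathbb R^n$. Inserting intermediate points, we may assume that $|\tilde y_j-y_j|<r_0$ for all $j$. For each $j$ there are then infinitely many $v_j$ with $v_j-y_j\in\Omega^*$ and $\tilde y_j-v_j\in\Omega^*$. Choose the $v_j$ distinct, and different from all $y_l$ and $\tilde y_l$. Then $\mathbf y\to\mathbf v\to\tilde{\mathbf y}$ is a chain of moves. ∎

### 5.2 Reversing the drift

**Proposition 9.** *For every measurable $\theta:\mathbb R\to\mathbb R$, we have $e^{i\theta(D)}\in\mathcal S$. In particular, $-\frac12D^2$ is available.*

*Proof.* Fix a positive $k_0\in\Omega^*$, and let $r=k_0/(L+\frac12)$ with $L$ a large integer. For integers $|j|\le r^{-2}$, put

$$
I_j=\big[jr-\tfrac r2+r^2,\ jr+\tfrac r2-r^2\big],\qquad v_j=jr+k_0,\qquad A_j=I_j\cap(v_j-\Omega).
$$

Each $v_j$ lies in $r(\mathbb Z+\frac12)$, so $(I_j,v_j)$ is a configuration. Since $k_0$ is a density point, $|A_j|=(1-o(1))r$, uniformly in $j$.

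Define an adapted family by $\hat f_j=|A_j|^{-1/2}\mathbf 1_{A_j}$. The orthogonal projection onto its span tends strongly to the identity as $L\to\infty$, as one checks on functions with $\hat f\in C_c$. It therefore suffices to approximate $e^{i\theta(D)}$ on the vectors $f_j$, to any accuracy, for each fixed large $L$.

Put $\tilde f_j=Ke^{i\theta(D)}f_j$. Since $\Omega$ is symmetric, this family is adapted to $(-I_j,-v_j)$. So $(f_j)$ concentrates at $\mathbf v$, and $(\tilde f_j)$ concentrates at $-\mathbf v$. Both points have distinct entries.

Choose $\mathbf y$ with distinct entries in $\Omega^*$. By Lemmas 7 and 8, both families concentrate at $\mathbf y$. Apply Lemma 7 to the move $\mathbf y\to\mathbf 0$, and then multiply by $e^{-i\sigma x}\in\mathcal S$. We obtain $U,\tilde U\in\mathcal S$ and **real** functions $w_j$ such that

$$
\|Uf_j-w_j\|\le\varepsilon,\qquad\|\tilde U\tilde f_j-w_j\|\le\varepsilon .
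$$

Since $Kw_j=w_j$ and $K\tilde f_j=e^{i\theta(D)}f_j$, it follows that

$$
\|K\tilde U^*K\,Uf_j-e^{i\theta(D)}f_j\|\le2\varepsilon .
$$

By Lemma 3(ii), $K\tilde U^*K\,U\in\mathcal S$. ∎

### 5.3 Generating all unitaries

**Multiplication operators.** Let $\mathcal F$ be the set of continuous real functions $F$ such that both $F$ and $-F$ are available. It is a translation-invariant vector space, it contains the constants, and it is closed under locally uniform convergence.

By Lemma 3 and Proposition 9, $W$ is available. Hence so is $W*\nu$ for every finite compactly supported measure $\nu\ge0$.

Let $F_0=W*\mathbf 1_{[0,1]}$ and $F_R=W*\mathbf 1_{[-R,R]}$ for $R>1$. Then $F_0$ and $F_R-F_R(0)-F_0$ are available. As $R\to\infty$, the derivative $F_R'=W(\cdot+R)-W(\cdot-R)$ tends to zero locally uniformly. So $-F_0$ is available, and $F_0\in\mathcal F$.

Suppose a compactly supported real measure annihilates $\mathcal F$. Then it annihilates all translates of $F_0'$. Since $\widehat{F_0'}\ne0$ almost everywhere on $\Omega$, the Fourier transform of the measure vanishes on a set of positive measure. This transform is entire, so the measure is zero. By the Hahn–Banach theorem, $\mathcal F$ contains every continuous real function.

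**Bounded operators.** Let $\mathfrak g$ be the set of bounded self-adjoint operators $A$ such that $\pm A$ are available. It is a real vector space, closed under strong limits of bounded sequences. By the group commutator formula it is also closed under $(A,B)\mapsto i[A,B]$. It contains all bounded real functions of $D$ and all bounded continuous real functions of $x$.

Let $a\ne0$ and $\omega\in\mathbb C$. Let $\theta$ be real, bounded, and supported in an interval $J$ of length less than $|a|$. Put $Q=\mathbf 1_{J+a}(D)$ and $F=\omega e^{iax}+\bar\omega e^{-iax}$. Since $Q\theta(D)=0$,

$$
i\big[\theta(D),i[Q,F]\big]=QF\theta(D)+\theta(D)FQ=\omega e^{iax}\theta(D)+\big(\omega e^{iax}\theta(D)\big)^* .
$$

So this operator lies in $\mathfrak g$.

Let $\mathcal A$ be the complex span of the operators $e^{iax}\theta(D)$, where $a\in\mathbb R$ and $\theta$ is bounded, measurable and compactly supported. It is a $*$-algebra. Splitting $\theta$ into pieces with short supports shows that $\mathfrak g$ contains every self-adjoint element of $\mathcal A$.

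The strong closure of $\mathcal A$ contains all the operators $e^{iax}e^{ibD}$, which act irreducibly. By the bicommutant theorem, $\mathcal A$ is strongly dense in the bounded operators. By Kaplansky's density theorem, every bounded self-adjoint operator is the strong limit of a bounded sequence of self-adjoint elements of $\mathcal A$, and so lies in $\mathfrak g$.

Every unitary has the form $e^{iA}$ with $A$ bounded and self-adjoint. Hence $\mathcal S$ is the whole unitary group, and Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

We pass to the Kramers–Henneberger frame [10] and start the clock at $T$. Let $\xi''(t)=E(t-T)$, with $\xi(T)=\xi'(T)=0$. Define $\phi_T$ by

$$
\psi_T(t-T,x)=e^{i\xi'(t)\cdot x-\frac i2\int_T^t|\xi'|^2}\,\phi_T(t,x-\xi(t)).
$$

Then $\phi_T$ is a weak solution of

$$
i\partial_t\phi=-\tfrac12\Delta\phi+V(x+\xi(t))\phi, \tag{14}
$$

whose evolution is unitary. All constants below are independent of the path $\xi$.

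Define the unitary maps $(\mathcal J_tu)(x)=t^{-d/2}e^{i|x|^2/2t}u(x/t)$, so that $\phi_T(T)=\mathcal J_Tg$. For $u=u(t,y)$, a direct computation gives

$$
\big(i\partial_t+\tfrac12\Delta-V(\cdot+\xi)\big)\mathcal J_tu=\mathcal J_t\Big(i\partial_tu+\frac{\Delta u}{2t^2}-V(ty+\xi)u\Big). \tag{15}
$$

We shall find functions $u(t)$ such that, for all $t\ge T$,

$$
|u(t)|=|g|,\qquad\|\Delta u(t)\|\le Ct^{1/2},\qquad\|\phi_T(t)-\mathcal J_tu(t)\|\le CT^{-\kappa}. \tag{16}
$$

### 6.1 Deducing the theorem from (16)

We may assume $\kappa\le\frac12$. The kernel of the free evolution gives $|\widehat{\mathcal J_tu}|=|e^{i\Delta/2t}u|$. Also $\|e^{i\Delta/2t}u-u\|\le\|\Delta u\|/2t$. Together with (16), this proves (2).

By (16), $\psi_T(t)$ is within $CT^{-\kappa}$ of a unit vector whose sup norm is at most $CT^{-d/2}$. Thus $\psi_T(t)$ tends weakly to zero as $T\to\infty$, uniformly in $E$ and $t$. This handles the first term in (3).

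For the second term, take $\chi\in C_c(\mathbb R)$ with $0\le\chi\le1$, equal to $1$ on $[\inf\sigma(H),0]$ and to $0$ on $[\varepsilon^2/2,\infty)$. The potential $V$ is relatively compact with respect to $\Delta$, so $\chi(H)-\chi(-\frac12\Delta)$ is compact. Using (2), we get

$$
\|\mathbf 1_{(-\infty,0]}(H)\psi_T(t)\|\le\|\hat\psi_T(t)\|_{L^2(|k|<\varepsilon)}+o(1)\le C\varepsilon^{d/2}+o(1)
$$

as $T\to\infty$, uniformly in $E$ and $t$. Since $\varepsilon$ is arbitrary, (3) follows.

### 6.2 Proof of (16) for $d\ge3$

We use a smoothed phase of Dollard type [8]. Put $u=e^{-i\vartheta}g$, where

$$
\vartheta(t,y)=\int_T^t\frac Zs\Big(\big|y+\xi(s)/s\big|^2+s^{-1/4}\Big)^{-1/2}ds .
$$

Then $|\nabla\vartheta|\le Ct^{1/4}$ and $|\Delta\vartheta|\le Ct^{3/8}$, so $\|\Delta u\|\le Ct^{1/2}$.

For $r>0$ and $w\ne0$,

$$
0\le|w|^{-1}-(|w|^2+r^2)^{-1/2}\le|w|^{-1}\min(1,r/|w|)\le r^{1/4}|w|^{-5/4}.
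$$

Since $d\ge3$, the translates of $|w|^{-5/4}$ are bounded in $L^2(\operatorname{supp}g)$. Hölder's inequality gives $\|V_s(ty+\xi)g\|\le Ct^{-d/p}$. Taking $r=t^{-1/8}$, we see that (15) has norm at most

$$
C\big(t^{-1-1/32}+t^{-3/2}+t^{-d/p}\big).
$$

Since $p<d$, Duhamel's formula gives (16).

### 6.3 Proof of (16) for $d=2$

Here we prove (16) with $u(t)=g$. The direct bound on (15) is $C/t$, which is not integrable. We gain a power of $t$ by showing that a solution can concentrate near only a small proportion of the rays $x=ty$.

It suffices to prove that every solution $\phi$ of (14) of norm $1$ satisfies

$$
\big|\langle\phi(t_1),\mathcal J_{t_1}g\rangle-\langle\phi(T),\mathcal J_Tg\rangle\big|\le CT^{-\kappa}\qquad(1\le T\le t_1\le2T), \tag{17}
$$

for every path $\xi$. Indeed, by duality (17) says that the evolution maps $\mathcal J_Tg$ to within $CT^{-\kappa}$ of $\mathcal J_{t_1}g$. Summing over dyadic time intervals then gives (16).

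Let $\lambda=T^{1/28}$. Fix a real even $\zeta\in C_c^\infty(\mathbb R^2)$ with integral $1$, and put $\zeta_\lambda=\lambda^2\zeta(\lambda\,\cdot)$. Define the concentration set

$$
\mathcal C=\big\{(t,x)\in[T,2T]\times\mathbb R^2:\ |(\zeta_\lambda*\phi(t))(x)|>1/\lambda\big\}.
$$

**Covering $\mathcal C$.** Split $[T,2T]$ into at most $2T\lambda^{-6}$ intervals of length at most $\lambda^6$. Fix one of them, with left endpoint $t_0$, and let $(t,x)\in\mathcal C$ with $t$ in this interval.

Let $w$ solve (14) with $w(t)=\zeta_\lambda(\cdot-x)$, so that $\|w\|\le C\lambda$. The Heisenberg equations for momentum and position give, for $t_0\le s\le t$,

$$
\|\nabla w(s)\|\le\|\nabla\zeta_\lambda\|+\lambda^6\|\nabla V\|_\infty\|w\|\le C\lambda^7,
$$

$$
\big\||\cdot-x|\,w(t_0)\big\|\le\big\||\cdot|\,\zeta_\lambda\big\|+\int_{t_0}^t\|\nabla w(s)\|\,ds\le C\lambda^{13}.
$$

Let $R=C_1\lambda^{14}=C_1\sqrt T$, with $C_1$ large. Then $w(t_0)$ has norm at most $1/(2\lambda)$ outside $B(x,R)$. By unitarity,

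$$
\frac1\lambda<|\langle w(t_0),\phi(t_0)\rangle|\le C\lambda\,\|\phi(t_0)\|_{L^2(B(x,R))}+\frac1{2\lambda}.
$$

So $\phi(t_0)$ has mass at least $\lambda^{-4}/C$ in $B(x,R)$. At most $C\lambda^4$ such balls can be disjoint. All the points $x$ arising from this time interval therefore lie in at most $C\lambda^4$ balls of radius $2R$.

Since $R+\lambda^6\le C\sqrt T$, it follows that the set

$$
Y=\{x/t:(t,x)\in\mathcal C\}\cap\operatorname{supp}g
$$

is covered by at most $CT\lambda^{-2}$ discs of radius $CT^{-1/2}$.

**Removing these rays.** Mollify the indicator of the $2T^{-1/2}$-neighbourhood of $Y$ at scale $T^{-1/2}$. This gives a smooth function $\chi$ with $0\le\chi\le1$ and

$$
\chi=1\text{ on }Y,\qquad|\operatorname{supp}\chi|\le C\lambda^{-2},\qquad|\nabla^k\chi|\le CT^{k/2}\quad(k=1,2).
$$

Put $g_1=(1-\chi)g$. Then

$$
\|g-g_1\|\le C/\lambda,\qquad\|\Delta g_1\|\le CT/\lambda,\qquad\|\nabla g_1\|_\infty\le C\sqrt T .
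$$

Let $F(t)=V(\cdot+\xi(t))\,\mathcal J_tg_1$. By (15), the left side of (17) is at most

$$
\frac C\lambda+\int_T^{2T}|\langle\phi(t),F(t)\rangle|\,dt .
$$

The function $F$ vanishes on $\mathcal C$. Both $\mathcal J_tg_1$ and its gradient are bounded by $C/T$. Under hypothesis (a), $V$ is bounded and belongs to $L^p\cap H^1$. Hence $\|F(t)\|_p+\|\nabla F(t)\|\le C/T$.

Now write

$$
\langle\phi,F\rangle=\langle\phi,F-\zeta_\lambda*F\rangle+\langle\zeta_\lambda*\phi,F\rangle .
$$

The first term is bounded by $C\|\nabla F\|/\lambda\le C/(\lambda T)$. Off $\mathcal C$, the function $\zeta_\lambda*\phi(t)$ is bounded by $1/\lambda$ and has $L^2$ norm at most $C$. By interpolation, its $L^{p'}$ norm there is at most $C\lambda^{-(2/p-1)}$. So the second term is bounded by $C\lambda^{-(2/p-1)}/T$.

This proves (17) with $\kappa=(2/p-1)/28$, and completes the proof of Theorem 2. ∎

**Proof of the Corollary.** For $d=1$ we have $V\in L^2$, so Theorem 1 applies. For $d\ge2$ we have $V\in L^p$ for all $p<d$ close to $d$, and for $d=2$ also $\nabla V\in L^2\cap L^\infty$. So Theorem 2 applies. ∎
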